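# Complete Identification from Marginal, Conditional and Experimental Distributions under Unrestricted Confounding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Combining studies requires knowing which distributions are determined by the ones they report. Complete causal identification algorithms do not accept arbitrary marginal and conditional distributions as inputs, and the do-calculus is incomplete for such inputs. We solve this problem for positive laws when unmeasured confounding is unrestricted. A single *cycle rule*, together with marginalization and conditioning, derives every identified distribution, and identification is decidable in polynomial time. The result covers observational and experimental inputs from several populations, on any directed acyclic graph. It also solves the implication problem for conditional independence statements about one *anchor* variable under positivity. Some identified distributions have no finite sum-product formula. Nevertheless, under density bounds, means of identified margins in the observational problem have finite efficiency bounds, and we construct doubly robust one-step estimators that attain them.

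## 1 Introduction

A study seldom reveals the joint law of all variables of interest. A cohort gives the law of an outcome given exposures, a case-control study gives the reverse conditional, and a survey gives a margin. A trial gives such distributions under an intervention, often in another population. The first question in combining them is which further distributions they determine.

Complete algorithms exist when the input is one observational joint law (Shpitser and Pearl, 2006; Huang and Valtorta, 2006). They also exist for experimental joint laws (Lee et al., 2019; Kivva et al., 2022) and for ancestral margins of such laws (Lee and Shpitser, 2020). For arbitrary marginal and conditional inputs, Tikka et al. (2021) proposed a search over the rules of probability and the do-calculus, and left its completeness open. Kivva et al. (2026) recently showed that the do-calculus is not complete for this problem.

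To our knowledge, several gaps remain even when no unconfoundedness is assumed. First, the classical theory of conditional specification asks when the inputs determine the *joint* law (Besag, 1974; Gelman and Speed, 1993). It has no necessary and sufficient condition for a margin or conditional to be determined when the joint law is not. Second, it is not known which rules would make the calculus complete. Third, the semiparametric theory of data fusion (Li and Luedtke, 2023; Graham et al., 2024) takes identification as an assumption. It does not say which patterns of inputs guarantee that an influence function exists.

Our approach has parallels in Guo et al. (2023). In the front-door model, they use Bayes' rule to express a density ratio through the conditional probability of a binary variable. They also exploit the invariance of a kernel to an anchor variable: the anchor can be set to a reference level, and the resulting influence functions can be combined to minimize variance. We let an anchor choose between two candidate laws. Each input then becomes an invariance of a density ratio, and identification becomes the question of which invariances imply which others.

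This work makes four contributions. First, we give a sound and complete polynomial-time criterion for identifying any conditional from any list of conditionals (Section 3). Second, we show that no method returning finite sum-product formulas can be complete (Section 3.3). Third, we extend completeness to experiments and heterogeneous populations under unrestricted confounding (Section 4). Finally, we prove that identification is stable and construct efficient estimators (Section 5). Proofs are in the appendices.

## 2 Data fusion model

### 2.1 Inputs, queries and identification

Let $V$ be finite. Each $X_v$ takes values in a standard Borel space with a reference probability measure $\mu_v$, and $\mu=\bigotimes_v\mu_v$. A law is *positive* if it has a $\mu$-density $p>0$. Equalities of functions hold $\mu$-almost everywhere.

Write $p_S$ for the density of $X_S$. For $B\subseteq T\subseteq V$, the *pair* $(T,B)$ denotes the conditional
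$$p(T\mid B)=p_T/p_B .$$
Margins have $B=\emptyset$. We are given *inputs* $(T_k,B_k)$, $k=1,\dots,K$, and a *query* $(T,B)$ with $B\ne T$. The query is *identified* if, for every choice of state spaces, positive laws that agree on all inputs also agree on the query.

### 2.2 Anchor formulation and prior results

For two positive laws $p,p'$, put $f_S=p'_S/p_S$. Expectations are under $p$. Then
$$f_S=E(f_{S'}\mid X_S)\ \text{ for } S\subseteq S',\qquad p(T\mid B)=p'(T\mid B)\iff f_T=f_B. \tag{1}$$
The last condition holds exactly when $f_T$ is a function of $x_B$.

Let a fair binary anchor $Z$ decide whether $X$ is drawn from $p$ or $p'$. By Bayes' rule, $f_S$ is the posterior odds of $Z$ given $X_S$. Agreement on $(T,B)$ is therefore the statement $Z\perp X_{T\setminus B}\mid X_B$.

Implication between conditional independence statements is undecidable in general (Li, 2023). Complete axioms are known for marginal statements (Geiger et al., 1991) and saturated statements (Geiger and Pearl, 1993). The cyclic rules by which Studený (1992) ruled out a finite axiomatization are statements about one anchor. Sagiv and Walecka (1982) solved the database analogue of the one-anchor problem, where positivity plays no role.

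Cycles of discrete conditionals have also been used to recover margins as stationary laws (Evans, 2015; see also Kuo and Wang, 2019). Lemma 3.1 below combines that argument with evaluation at a reference level. Our main contribution is the converse: iterating this one rule finds everything that is identified.

## 3 Proposed identification procedure

### 3.1 The cycle rule

Draw an arrow $k\to l$ between two inputs whenever $B_l\subseteq T_k$. That is, input $k$ involves every variable on which input $l$ conditions.

**Lemma 3.1 (Cycle rule).** *Let $k_1\to\cdots\to k_r\to k_1$ be a closed walk, and let $C=\bigcap_jB_{k_j}$. Then each $(T_{k_j},C)$ is identified. Only positivity of the margins on the sets $T_{k_j}$ is needed.*

The rule is constructive. Start from a value of $X_{B_{k_1}}$, draw from input $k_1$, keep the coordinates in $B_{k_2}$, and continue around the walk. This Markov chain leaves $x_C$ fixed and has $p_{B_{k_1}}$ as a stationary density. Every positive stationary density has the same conditional given $x_C$. See Appendix S1 for proofs.

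The chain rule is the case of the inputs $p(y\mid x)$ and $p(x)$. Recovery of $p(x,y)$ from $p(y\mid x)$ and $p(x\mid y)$ is another cycle of length two.

Shrinking a conditioning set can create new arrows, so we iterate.

*Step 1.* Find the strongly connected components of the arrow graph.

*Step 2.* In each component, replace every $B_k$ by the intersection of the component's conditioning sets.

*Step 3.* Repeat until nothing changes. Call the final conditioning set of input $k$ its *core* $C_k$.

Inputs with the same conditioning set point to each other, so components can only merge. There are at most $K+1$ rounds, and the running time is $O(K^3|V|)$.

### 3.2 Completeness

**Theorem 3.2 (Complete identification criterion).** *The query $(T,B)$ is identified if and only if*
$$C_k\subseteq B\quad\text{and}\quad T\subseteq T_k\qquad\text{for some }k. \tag{2}$$
*If (2) fails, there are two positive laws that agree on every input and disagree on the query. They can be chosen arbitrarily close to uniform, with each $X_v\in\{-1,1\}^{K+1}$.*

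See Appendix S2 for a proof. When (2) holds, the query follows from $p(T_k\mid C_k)$ by marginalizing and conditioning. The counterexamples transfer to any state spaces that can be split into $2^{K+1}$ sets of positive measure, including continuous ones.

For example, take the inputs
$$p(x_1,x_4\mid x_2),\quad p(x_2\mid x_3),\quad p(x_3\mid x_1),\quad p(x_5\mid x_4).$$
The first three form a cycle, so their conditioning sets become empty. The fourth joins them in the second round. Thus $p(x_4,x_5)$ is identified and $p(x_1,x_2,x_3)$ is not.

**Corollary 3.3 (Implication for one anchor).** *The statements $Z\perp X_{T_k\setminus B_k}\mid X_{B_k}$, $k\le K$, imply $Z\perp X_{T\setminus B}\mid X_B$ for all positive laws of $(Z,X)$ if and only if (2) holds.*

For sufficiency, apply Theorem 3.2 to $p(x)$ and $p(x\mid z)$ for almost every $z$. For necessity, let a fair binary $Z$ choose between the two counterexample laws.

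### 3.3 Finite formulas do not suffice

Existing causal identification algorithms return *sum-product formulas*. These are finite expressions built from the inputs and constants by arithmetic operations and sums over dummy variables.

**Theorem 3.4 (No finite formula).** *The inputs $p(x_1\mid x_2)$, $p(x_2\mid x_3)$ and $p(x_3\mid x_1)$ identify $p(x_1)$. No single sum-product formula equals $p(x_1)$ for all positive laws on all finite state spaces.*

See Appendix S3 for a proof. Any complete calculus therefore needs a further operation, such as taking a stationary law.

## 4 Experiments and heterogeneous populations

Let $\mathcal G$ be a directed acyclic graph on $V$. Each variable has mechanisms labelled $a=1,\dots,d_v$:
$$X_v=F_{v,a}(X_{\mathrm{pa}(v)},U).$$
One unmeasured variable $U$, with an arbitrary law, enters all mechanisms. The model thus imposes the exclusion restrictions of $\mathcal G$ and leaves confounding unrestricted. Different labels describe populations in which the mechanism of $v$ may differ.

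A *regime* $\omega$ gives each $v$ a label $\omega_v\in\{0,\dots,d_v\}$. Label $0$ means that $X_v$ is set by intervention to a value $x_v^*$. We assume that the remaining variables have a positive law in every regime and for every $x^*$.

Each input, and the query, is a marginal or conditional law of non-intervened variables in some regime, given for all $x^*$. Identification is defined as before, now over these structural models.

Let $\mathrm{an}_\omega(v)$ consist of $v$ and its ancestors after the edges into intervened vertices are deleted. For $\omega_v\ne0$, the *copy* of $v$ in regime $\omega$ is
$$\langle v,\omega\rangle=\big(v,\ \omega|_{\mathrm{an}_\omega(v)}\big).$$
This is the usual merging of identical potential outcomes (Shpitser and Pearl, 2007). Each input and the query now becomes a pair of sets of copies.

**Theorem 4.1 (Completeness under unrestricted confounding).** *For every $\mathcal G$, every list of inputs and every query, the query is identified if and only if (2) holds for the corresponding sets of copies. This is decidable in polynomial time.*

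See Appendix S4 for a proof. The criterion remains sound when assumptions that restrict confounding are added.

## 5 Inference and asymptotic properties

### 5.1 Stability

We return to the model of Section 2. For $g\in L^2(p)$, write $g_S=E(g\mid X_S)$, and let $\|\cdot\|$ be the $L^2(p)$ norm.

**Theorem 5.1 (Stability).** *If $\Lambda^{-1}\le p\le\Lambda$, there is a constant $M$, depending only on $\Lambda$ and $K$, such that for all $g\in L^2(p)$,*
$$\max_k\|g_{T_k}-g_{C_k}\|\le M\max_k\|g_{T_k}-g_{B_k}\|. \tag{3}$$

See Appendix S5 for a proof. Taking $g=p'/p$ shows that errors in the inputs propagate at most linearly, whatever the state spaces.

### 5.2 Efficiency bound

Consider $\psi=E\,h(X_T)$, where $h$ is bounded and the margin on $T$ is identified. We retain the inputs with empty core and renumber them $1,\dots,K$. Their cores stay empty when the others are removed, because components only merge. Efficiency below is relative to these sources. If the joint law is identified, all sources are retained.

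We observe $n$ independent copies of $(S,X_{T_S})$, where $S=k$ with known probability $\lambda_k>0$. Source $k$ has law $Q_k$, with density
$$q_k=q_{k,B_k}\,p(T_k\mid B_k).$$
The model requires only that $p$ and each $q_{k,B_k}$ be bounded away from zero and infinity. Define
$$w_k=p_{B_k}/q_{k,B_k},\qquad H_k(p)=\{m\in L^2(p_{T_k}):E(m\mid X_{B_k})=0\},$$
$$\mathcal D(p)=\Big\{m\in\prod_kH_k(p):\sum_km_k=h-\psi\Big\},\qquad J(m)=\sum_k\lambda_k^{-1}E(w_km_k^2).$$

**Theorem 5.2 (Finite efficiency bound).** *The set $\mathcal D(p)$ is nonempty. Each $m\in\mathcal D(p)$ gives an influence function $\Phi_m=w_Sm_S/\lambda_S$ with variance $J(m)$. The efficient influence function is $\Phi_{m^\star}$, where $m^\star$ is the unique minimizer of $J$ over $\mathcal D(p)$.*

The description of influence functions by such decompositions is due to Graham et al. (2024). The new point is that identification guarantees their existence.

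### 5.3 One-step estimation

On one half of the sample, construct weights $\hat w_k(x_{B_k})$, a constant $\hat c$, and functions $\hat m_k(x_{T_k})$ with $h=\hat c+\sum_k\hat m_k$. With $\mathrm P_n$ the empirical mean over the other half, compute
$$\hat c+\mathrm P_n(\hat w_S\hat m_S/\lambda_S).$$
Exchange the halves and average to obtain $\psi^+$. Since $\psi=\hat c+\sum_kE_{Q_k}(w_k\hat m_k)$, the conditional bias on each half is exactly
$$R_2=\sum_kE_{Q_k}\big[(\hat w_k-w_k)\,E(\hat m_k\mid X_{B_k})\big]. \tag{4}$$

The estimator is therefore doubly robust. If $\|\hat w_k\|_\infty$ and $\|\hat m_k\|$ are bounded, it is consistent whenever, for each $k$, either factor in (4) tends to zero in $L^2$.

For a concrete construction, suppose $\Lambda^{-1}\le p\le\Lambda$ with $\Lambda$ known, and let $\tilde q_k$ estimate $q_k$. Among densities with these bounds, let $\hat p$ minimize
$$\max_k\|\hat p(T_k\mid B_k)-\tilde q_k(T_k\mid B_k)\|_\infty$$
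to within $1/n$. Set $\hat c=E_{\hat p}h$ and $\hat w_k=\hat p_{B_k}/\tilde q_{k,B_k}$. Let $\hat m$ minimize $\hat J(m)=\sum_k\lambda_k^{-1}E_{\hat p}(\hat w_km_k^2)$ over $\mathcal D(\hat p)$.

**Theorem 5.3 (Asymptotic linearity of $\psi^+$).** *If $\max_k\|\tilde q_k-q_k\|_\infty=o_P(n^{-1/4})$, then*
$$\psi^+-\psi=\frac1n\sum_{i=1}^n\Phi_{m^\star}(S_i,X_{i,T_{S_i}})+o_P(n^{-1/2}).$$

See Appendix S6 for proofs of both theorems. The rate condition concerns the sources separately. The joint law need not be identified, and $\hat p$ need not converge.

## 6 Discussion

For positive laws with unrestricted confounding, one rule accounts for all identification from marginal, conditional and experimental inputs. The rule may require a stationary law, but it is stable and compatible with root-$n$ inference.

The results have three limits. For diagrams that restrict confounding, such as the front-door diagram, our criterion is sufficient but not necessary. Necessity is also not claimed for prescribed small state spaces, such as binary variables. Finally, the estimator in Section 5.3 shows that the bound is attainable, but we have not studied its computation or finite-sample behavior.

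# Supplementary Materials

## S1 Proof of the cycle rule

Write $T_j,B_j$ for $T_{k_j},B_{k_j}$, with indices modulo $r$, so that $B_{j+1}\subseteq T_j$.

*Claim.* If positive integrable functions $u_j(x_{B_j})$ satisfy $u_{j+1}=E(u_j\mid X_{B_{j+1}})$ for all $j$, then they all equal one function of $x_C$.

By Jensen's inequality, $E\sqrt{u_{j+1}}\ge E\sqrt{u_j}$. Going around the walk forces equality at every step. Strict concavity gives $u_{j+1}=u_j$ almost surely. Both are functions of $x_{T_j}$, and $p_{T_j}>0$, so the equality holds $\mu$-almost everywhere.

Now suppose $a(x_D)=b(x_{D'})$ $\mu$-almost everywhere. By Fubini's theorem, there is a reference value $x^*_{D'\setminus D}$ such that
$$a(x_D)=b(x_{D\cap D'},x^*_{D'\setminus D})$$
for almost every $x_D$. The common function thus depends only on $x_{D\cap D'}$. Repeating this argument proves the claim.

If two laws agree on the inputs, (1) shows that $u_j=f_{B_j}=f_{T_j}$ satisfy the hypothesis of the claim. Hence $f_{T_j}=f_C$, which proves the lemma.

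If $\pi$ is a positive stationary density, put $u_1=\pi/p_{B_1}$. After step $j$, the retained coordinates have density $u_{j+1}p_{B_{j+1}}$, where $u_{j+1}=E(u_j\mid X_{B_{j+1}})$. Stationarity gives $u_{r+1}=u_1$. By the claim, $\pi/p_{B_1}$ depends only on $x_C$. ∎

## S2 Proof of Theorem 3.2

**Sufficiency.** Every strongly connected component has a closed walk through all its members. By Lemma 3.1, two laws that agree on the inputs satisfy $f_{T_k}=f_{C_k}$. Under (2), equation (1) then gives $f_T=f_{C_k}=f_B$.

**Necessity.** Suppose (2) fails. We work with the reduced pairs $(T_k,C_k)$, which determine the original inputs. In their arrow graph, two pairs lie in the same component exactly when they have the same core.

*Step 1: Locate the query.* If no $k$ satisfies $C_k\subseteq T\subseteq T_k$, append the trivial pair $(T,T)$, with core $T$.

This pair forms its own component. Otherwise a simple cycle would leave it through an old pair $l$ and return through an old pair $k$, with $C_l\subseteq T\subseteq T_k$. Then $k\to l$, and there is a path from $l$ to $k$ among the old pairs. Hence $C_k=C_l\subseteq T\subseteq T_k$, a contradiction.

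Whether or not a pair was appended, there is now an index $k_0$ with
$$C_{k_0}\subseteq T\subseteq T_{k_0},\qquad C_{k_0}\not\subseteq B. \tag{5}$$

*Step 2: Order the cores.* List the components so that arrows between different components point forward. A component with empty core must come last. Let $U_1,\dots,U_m$ be the nonempty cores in this order, so $m\le K+1$. Define
$$j(S)=\min\{j:U_j\subseteq S\},$$
with $j(S)=\infty$ if there is no such $j$.

If $U_j\subseteq T_k$, then $k$ points to the component with core $U_j$. That component therefore cannot precede the component of $k$. Consequently, whenever $C_k\subseteq S\subseteq T_k$,
$$U_{j(S)}=C_k\ \text{ if }C_k\neq\emptyset,\qquad j(S)=\infty\ \text{ if }C_k=\emptyset. \tag{6}$$

*Step 3: Construct the laws.* Let $X_v=(\varepsilon_{1,v},\dots,\varepsilon_{K+1,v})$ be a vector of signs, let $\mu$ be uniform, and put
$$\chi_j=\prod_{v\in U_j}\varepsilon_{j,v}.$$
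This is additive secret sharing (Benaloh and Leichter, 1988). Under $\mu$, given $X_S$, the signs $\chi_j$ with $U_j\subseteq S$ are known, and the others are independent and fair.

For $z=\pm1$ and $0<\theta<1$, define
$$p^z=(1+\theta z\chi_1)\prod_{j<m}(1+\theta\chi_j\chi_{j+1}).$$
This is a positive density, and it tends to $1$ as $\theta\to0$. Averaging over a fair sign $b$ turns $(1+\alpha ab)(1+\beta bc)$ into $1+\alpha\beta ac$. Integrating out the unknown signs therefore gives
$$p^z_S=\big(1+\theta^{j(S)}z\chi_{j(S)}\big)\times(\text{a factor free of }z),$$
where the first factor is absent if $j(S)=\infty$. For $p=p^{-1}$ and $p'=p^{+1}$,
$$f_S=\frac{1+\theta^{j(S)}\chi_{j(S)}}{1-\theta^{j(S)}\chi_{j(S)}},$$
with $f_S=1$ if $j(S)=\infty$.

By (6), $f_{T_k}=f_{B_k}$ for every input. By (5) and (6), $f_T$ depends on every variable of $C_{k_0}$, including one outside $B$. The laws thus disagree on the query. ∎

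## S3 Proof of Theorem 3.4

Identification follows from Lemma 3.1. The rest is a locality argument of the kind used for logics with aggregation (Hella et al., 2001).

Let all three variables take values in $\mathbb Z_N$. Put $\delta=1/10$, $\nu(0)=2/(N+1)$, and $\nu(x)=1/(N+1)$ for $x\neq0$. Define
$$\kappa(x\mid y)=\delta\,\mathbb I(x=y+1)+(1-\delta)\nu(x).$$
Its stationary law solves $\pi(x)=\delta\pi(x-1)+(1-\delta)\nu(x)$, so
$$\pi(x)=\frac1{N+1}\Big(1+\frac{(1-\delta)\delta^x}{1-\delta^N}\Big),\qquad 0\le x<N.$$
These values are distinct, and any two have ratio at most $2$. Hence
$$\kappa(x\mid y)/\pi(x)-1\ge-\delta\pi(x-1)/\pi(x)\ge-2\delta.$$
With $x_4=x_1$, the function
$$p(x)=\pi(x_1)\pi(x_2)\pi(x_3)\Big[1+\sum_{i=1}^3\Big(\frac{\kappa(x_i\mid x_{i+1})}{\pi(x_i)}-1\Big)\Big]$$
is therefore positive. Each summand has $\pi$-mean zero in either argument. So $p$ is a law with margins $\pi$, and all three inputs equal $\kappa$.

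For tuples $a,b$ in $\mathbb Z_N$, set $a_0=b_0=0$. Call them *$d$-alike* if, for all $i,j$ and integers $|t|\le d$,
$$a_i-a_j\equiv t\iff b_i-b_j\equiv t.$$
We claim that each formula takes equal values on $d$-alike tuples, for some $d$ independent of $N$. This holds for $\kappa$ with $d=1$, and arithmetic operations preserve it.

For a sum, suppose the summand has the property with parameter $d$, and let $a,b$ be $2d$-alike. The map $a_i+t\mapsto b_i+t$, $|t|\le d$, is a well-defined bijection between their $d$-neighborhoods. Extend it to a permutation $\phi$ of $\mathbb Z_N$. Then $(a,y)$ and $(b,\phi(y))$ are $d$-alike for every $y$, so the sums over $y$ agree. This proves the claim.

Set any free variable other than $x_1$ to $0$. For large $N$, the points $d+1$ and $d+2$ are $d$-alike. The formula takes the same value at both, and $\pi$ does not. ∎

## S4 Proof of Theorem 4.1

**Sufficiency.** Fix $x^*$. Equal copies are the same function of $U$, so a structural model defines a joint law of the copies. Its margin on each input is positive. This is all that Lemma 3.1 and the sufficiency argument in Appendix S2 use.

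**Necessity.** Apply Theorem 3.2 to the set of all copies. This gives densities $p^{\pm1}$, with every copy valued in $\{-1,1\}^{K+1}$. It suffices to realize each $p^z$, for small $\theta$, by a structural model whose law in each regime, for every $x^*$, is the margin of $p^z$ on that regime's copies. We perturb uniform response functions, in the spirit of Evans (2018).

Call a nonempty product of sign coordinates a *character*. Expand $p^z=1+\sum_\chi c_\chi\chi$ in characters, where $\sum_\chi|c_\chi|\to0$ as $\theta\to0$. The margin for regime $\omega$ keeps exactly the characters all of whose copies belong to $\omega$. Discard characters that no regime keeps.

Let $U$ be the table of all values $F_{v,a}(x_{\mathrm{pa}(v)})$. Let $E_0$ denote expectation when its entries are independent and uniform. Under this law, the outcome $X^\omega$ of each regime is uniform on its non-intervened coordinates. We construct, for each remaining $\chi$, a function $D_\chi(U)$ such that
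$$E_0(D_\chi\mid X^\omega=x)=\chi(x)\,\mathbb I(\omega\text{ keeps }\chi)\quad\text{for all }\omega,\ x^*. \tag{7}$$
Then $E_0D_\chi=0$, and $1+\sum_\chi c_\chi D_\chi$ is a positive density for $U$ when $\theta$ is small. By (7), it produces the required law in every regime.

*Building block.* For a character $\alpha$ of $x_v$, a function $\varphi$ of $x_{\mathrm{pa}(v)}$ and a label $a\geq1$, put
$$L_{v,a}[\alpha,\varphi]=\sum_y\varphi(y)\,\alpha\big(F_{v,a}(y)\big).$$
Conditioning on $X^\omega=x$ fixes the single entry $F_{v,\omega_v}(x_{\mathrm{pa}(v)})=x_v$ for each non-intervened $v$. All other entries remain independent and uniform. Hence
$$E_0\big(L_{v,a}[\alpha,\varphi]\mid X^\omega=x\big)=\mathbb I(\omega_v=a)\,\varphi(x_{\mathrm{pa}(v)})\,\alpha(x_v), \tag{8}$$
and these expectations multiply across distinct vertices.

*Construction.* Choose a regime $\omega^0$ that keeps $\chi$. Write $\chi=\prod_{v\in A}\alpha_v(x_v)$, with one character for each vertex involved. Let $W=\bigcup_{v\in A}\mathrm{an}_{\omega^0}(v)$ and $I=\{u\in W:\omega_u^0=0\}$. By the definition of a copy, $\omega$ keeps $\chi$ exactly when $\omega=\omega^0$ on $W$.

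For each $u\in W\setminus A$, choose a character $\alpha_u$ of $x_u$ and a child $\mathrm{ch}(u)\in W\setminus I$. Such a child exists because $u$ has a directed path to $A$ in the intervened graph.

Let $\tau$ range over the labellings of $W$ that agree with $\omega^0$ outside $I$. Define
$$\varphi_v^\tau=\prod_{u\in W\setminus A:\ \tau_u\ne0,\ \mathrm{ch}(u)=v}\alpha_u(x_u),\qquad D^\tau=\prod_{v\in W:\ \tau_v\ne0}L_{v,\tau_v}[\alpha_v,\varphi_v^\tau].$$
When (8) is applied to $D^\tau$, each $\alpha_u$ with $u\notin A$ and $\tau_u\ne0$ occurs twice and cancels. Therefore
$$E_0(D^\tau\mid X^\omega=x)=\chi(x)\prod_{v\in W:\ \tau_v\ne0}\mathbb I(\omega_v=\tau_v).$$
Finally, $\mathbb I(\omega_u=0)=1-\sum_{a\ge1}\mathbb I(\omega_u=a)$. It follows that
$$D_\chi=\sum_\tau(-1)^{|\{u\in I:\ \tau_u\ne0\}|}D^\tau$$
satisfies (7).

The inputs and query involve at most $(K+1)|V|$ copies, each found by a graph search. The criterion is thus checked in polynomial time. ∎

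## S5 Proof of Theorem 5.1

Consider one closed walk of length $r$, with its current conditioning sets and the notation of Appendix S1. Put
$$a_j=\|g_{T_j}-g_{B_j}\|,\qquad b_j=\|g_{T_j}-g_{B_{j+1}}\|,\qquad a=\max_ja_j.$$
By Pythagoras' theorem,
$$\sum_jb_j^2=\sum_j\big(\|g_{T_j}\|^2-\|g_{B_{j+1}}\|^2\big)=\sum_ja_j^2.$$
Hence $\|g_{T_j}-g_{B_i}\|\le\sum_l(a_l+b_l)\le2ra$ for all $i,j$.

Let $\Pi_S$ be conditional expectation given $X_S$ under $\mu$. Since $\mu$ is a product measure, $\Pi_C=\Pi_{B_1}\cdots\Pi_{B_r}$. For $u=g_{T_j}$, telescoping gives
$$\|u-\Pi_Cu\|_\mu\le\sum_i\|u-\Pi_{B_i}u\|_\mu\le\sum_i\|u-g_{B_i}\|_\mu\le2\sqrt\Lambda\,r^2a.$$
The function $g_C$ is the best $L^2(p)$ approximation of $u$ by a function of $x_C$. Thus $\|g_{T_j}-g_C\|\le2\Lambda r^2a$.

Every component has a spanning closed walk of length at most $K^2$, and there are at most $K+1$ rounds. So (3) holds with $M=(2\Lambda K^4)^{K+1}$. ∎

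## S6 Details on inference and asymptotic properties

All cores are empty in this appendix. Under the density bounds, all $L^2$ norms below are equivalent.

### S6.1 Proof of Theorem 5.2

Define $\mathcal Ag=(g_{T_k}-g_{B_k})_k\in\bigoplus_kH_k(p)$. Let $u\in L^2(p_{T_l})$ have mean zero. By (3),
$$|E(ug)|=|E\{u(g_{T_l}-Eg)\}|\le M\|u\|\,\|\mathcal Ag\|.$$
So $\mathcal Ag\mapsto E(ug)$ is a bounded linear functional on the range of $\mathcal A$. The Riesz theorem gives $m\in\bigoplus_kH_k(p)$ with $E(ug)=\langle m,\mathcal Ag\rangle=E(g\sum_km_k)$ for all $g$. Therefore
$$u=\sum_km_k,\qquad\|m\|\le M\|u\|. \tag{9}$$
Taking $u=h-\psi$ shows that $\mathcal D(p)$ is a nonempty closed affine set. Hence $J$ has a unique minimizer on it.

Consider the paths $p(1+tg)$ and $q_{k,B_k}(1+ts_k)$, with $g$ and $s_k$ bounded and centered. Their score in source $k$ is $(\mathcal Ag)_k+s_k$, and the derivative of $\psi$ is $E\{(h-\psi)g\}$.

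A gradient must be orthogonal to every $s_k$. Up to source-specific constants, which are orthogonal to all scores and only add variance, it therefore has the form $w_Sm_S/\lambda_S$ with $m_k\in H_k(p)$. Its inner product with the score is $E(g\sum_km_k)$. It is thus a gradient exactly when $m\in\mathcal D(p)$. Its variance is $J(m)$, and the gradient of least variance is the efficient one. ∎

### S6.2 Proof of Theorem 5.3

Condition on the training half. Put $\epsilon=n^{-1}+\max_k\|\tilde q_k-q_k\|_\infty$, and work on the event that $\epsilon$ is small.

*Remainder.* The true $p$ is feasible in the definition of $\hat p$, so
$$\|\hat p(T_k\mid B_k)-p(T_k\mid B_k)\|_\infty=O(\epsilon). \tag{10}$$
For $g=\hat p/p$,
$$g_{T_k}-g_{B_k}=g_{B_k}\Big\{\frac{\hat p(T_k\mid B_k)}{p(T_k\mid B_k)}-1\Big\}.$$
Inequality (3) gives $\|\hat p_{T_k}-p_{T_k}\|=O(\epsilon)$, and hence $\|\hat w_k-w_k\|=O(\epsilon)$.

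The weights $\hat w_k$ are bounded above and below. Applying (9) under $\hat p$ then gives $\|\hat m\|=O(1)$. Since $\hat m_k\in H_k(\hat p)$, (10) gives $\|E(\hat m_k\mid X_{B_k})\|=O(\epsilon)$. By (4),
$$R_2=O(\epsilon^2)=o_P(n^{-1/2}).$$

*Convergence of $\hat m$.* Take $m\in\mathcal D(p)$ and let $u_k=E_{\hat p}(m_k\mid X_{B_k})$. By (10), $\|u_k\|=O(\epsilon)\|m\|$. Moreover,
$$h-E_{\hat p}h=\sum_k(m_k-u_k)+\sum_k(u_k-E_{\hat p}u_k).$$
Here $m_k-u_k\in H_k(\hat p)$. Decomposing each term of the last sum by (9) under $\hat p$ shows that $m$ is within $O(\epsilon)\|m\|$ of $\mathcal D(\hat p)$. The same holds with $p$ and $\hat p$ exchanged.

Let $d=\hat m-m^\star$, and let $\langle\cdot,\cdot\rangle_J$ and $\langle\cdot,\cdot\rangle_{\hat J}$ be the inner products associated with $J$ and $\hat J$. Each minimizer is orthogonal to all differences within its affine set. The approximation just proved therefore gives
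$$\langle\hat m,d\rangle_{\hat J}=O(\epsilon),\qquad\langle m^\star,d\rangle_J=O(\epsilon).$$
Subtracting, and using $\|d\|=O(1)$,
$$\hat J(d)\le O(\epsilon)+O(1)\sum_k\big\|(\hat p_{T_k}\hat w_k-p_{T_k}w_k)\,m_k^\star\big\|.$$
The multipliers of $m_k^\star$ are uniformly bounded and tend to zero in $L^2$. Truncating the fixed square-integrable functions $m_k^\star$ shows that the right side is $o_P(1)$. Hence $\|\hat m-m^\star\|=o_P(1)$, and likewise $\|\hat w_k\hat m_k-w_km_k^\star\|=o_P(1)$.

*Expansion.* On each evaluation half, the estimation error equals
$$\mathrm P_n\Phi_{m^\star}+(\mathrm P_n-\mathrm P)\big(\hat w_S\hat m_S/\lambda_S-\Phi_{m^\star}\big)+R_2,$$
where $\mathrm P$ is the observed data law. The middle term is $o_P(n^{-1/2})$ by Chebyshev's inequality, conditionally on the training half. Averaging over the two halves proves the theorem. ∎
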